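\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{strategy}{Strategy}
\numberwithin{equation}{section}

\begin{document}

\title[Average Case Sorting]{Average Case Sorting:
Fair Partitioning and Optimality up to $n^{o(1)}$ Comparisons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $\eps>0$, a random permutation of $n$ elements can be
sorted with $\log_2 n!+O(n^\eps)$ key comparisons on average. The best
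published bound on the excess over $\log_2 n!$ is $o(n)$. The algorithm
partitions its input around $n/4$ pivots. It also compares non-pivot elements
with each other, in such a way that almost every element is finally searched
for among a power of two of almost equally likely positions.

The main tool is a finite procedure that uses only comparisons with two equally
likely outcomes and produces intervals whose lengths, modulo powers of two, have
a prescribed distribution at every location.
\end{abstract}

\maketitle

\section{Introduction}

Let $\bar S(n)$ be the smallest average number of comparisons with which $n$
distinct elements in random order can be sorted. Writing $\lg$ for the binary
logarithm, we have the information-theoretic bound~\cite[\S5.3.1]{Knuth}
\[
  \bar S(n)\ge \lg n! = n\lg n-1.4426\ldots n+O(\log n).
\]
The question is how closely an algorithm can approach it.

Within the quicksort family, progress has come from better partitioning.
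Aum\"uller, Dietzfelbinger, Heuberger, Krenn, and Prodinger~\cite{ADHKP} found
the optimal strategy for two pivots and its exact cost, which is
$1.8n\ln n-2.382\ldots n+O(\log n)$. Any fixed number of pivots is treated
in~\cite{ADK,HIKLN}. In these algorithms, partitioning compares a non-pivot
element only with pivots. If the number of pivots grows with $n$, as in
samplesort~\cite{FM}, the leading term becomes optimal. What remains is a
rounding problem. A search among $c$ equally likely positions takes up to
$0.086\ldots$ comparisons more than $\lg c$, and it is free of waste only if $c$
is a power of two.

Ford and Johnson~\cite{FJ} reduced this waste by comparing elements with each
other before inserting them. Their algorithm uses at most
$n\lg n-1.3999n+o(n)$ comparisons on average~\cite{EWW}; see~\cite{SW} for a
finer analysis. Iwama and Teruyama~\cite{IT} reached $n\lg n-1.4106n+o(n)$.
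Sergeev~\cite{Sergeev} then removed the linear excess by inserting large groups
of elements. He showed that $\lg n!+o(n)$ comparisons suffice, even in the worst
case. His is the work closest to ours, and we share its idea that comparisons
among uninserted elements can cancel the rounding waste.

We show that, on average, the excess is smaller than every power of $n$. In
particular it is far below $\sqrt n$, although the number of elements between
two given quantiles already fluctuates by that much.

\section{Overview and Results}

\begin{theorem}\label{thm:main}
For every $\eps>0$ we have
\[
  \lg n!\le \bar S(n)\le \lg n!+O(n^\eps).
\]
\end{theorem}

By shuffling the input first, a randomized algorithm attains this expected cost
on every input. We count comparisons only. The constants are very large, and we
make no claim about running time or about the deterministic worst case.

The plan is as follows. We sort $n/4$ pivots recursively and insert the other
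elements into the resulting list. Suppose an element is known to lie in an
interval $I$ of quantiles. When the list has grown to $tn$ elements, it offers
about $tn|I|$ positions in $I$. A value of $t$ for which this is a power of two
is a \emph{level} of the element. If, at every location, the levels are spread
uniformly over $[1/4,1)$, we can insert each element at its level, and the list
grows at just the rate we assumed. This uniformity is needed with an error of
roughly $n^{-1/2}$. Moreover, the comparisons that create the intervals must
themselves be almost fair. The paper has three parts.

\subsection*{Part~\ref{part:routines}: Fair Routines}
Halving an interval does not change its levels, so elements have to be compared
with each other. We construct a procedure of constant size that takes elements
from a common interval and gives most of them \emph{exactly} the desired
distribution of levels (Theorem~\ref{thm:routine}). It borrows some auxiliary
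elements and, in expectation, gives back the same.

\subsection*{Part~\ref{part:prepare}: Preparing the Elements}
We apply this procedure repeatedly to the elements it leaves over. A small store
lends the auxiliary elements and completes groups that are too small.
Proposition~\ref{prop:prepare} describes the resulting levels.

\subsection*{Part~\ref{part:insert}: Inserting the Elements}
The actual numbers of positions still miss the powers of two by random amounts.
We push these errors into a few short intervals, which are left unsorted and are
prepared afresh in the next stage. After a constant number of stages, few
elements remain.

\section{Background: Loss, Ranges, and Clusters}

We take the keys, called \emph{values}, to be independent and uniform in
$(0,1)$. Our algorithm makes random choices; since we bound an average, these
can be fixed in the end. We write $[A]$ for the indicator of $A$.

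Let $p$ be the probability of one outcome of a comparison, given all earlier
outcomes and random choices. The \emph{loss} of the comparison is $1-H(p)$,
where $H$ is the binary entropy. It is \emph{fair} if $p=1/2$.

\begin{lemma}\label{lem:loss}
Once $m$ fixed elements are sorted, the expected number of comparisons that an
algorithm uses to finish the sorting is $\lg(n!/m!)$ plus its expected total
loss. The expected loss of a comparison is at most $\E(2p'-1)^2$, where $p'$ is
the conditional probability given any larger amount of information.
\end{lemma}

\begin{proof}
The first claim is the chain rule for entropy. The second follows from
$H(p)\ge4p(1-p)$ and Jensen's inequality.
\end{proof}

\begin{lemma}\label{lem:tree}
Consider a binary search tree of height $h$ whose leaf $L$ is reached with
probability $m_L/M$. Fix $k$ and let $q_L=2^{k-\mathrm{depth}(L)}$. The expected
loss of the search is at most
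$\frac{4h}{M}\sum_L(\sqrt{m_L}-\sqrt{q_L})^2$.
\end{lemma}

\begin{proof}
The two subtrees of a node have the same sum $q$ of the $q_L$. Let $m_1,m_2$ be
their sums of the $m_L$. The node contributes at most $1/M$ times
\[
  \frac{(m_1-m_2)^2}{m_1+m_2}\le2(\sqrt{m_1}-\sqrt{m_2})^2
  \le4\sum_{i=1}^2(\sqrt{m_i}-\sqrt q)^2 .
\]
By the triangle inequality in $\ell^2$, the last sum is at most the
corresponding sum over the leaves below the node.
\end{proof}

Next we describe partial information by polytopes, as in~\cite{Stanley}. Take
elements with independent uniform values in given intervals. We allow
comparisons between them and \emph{cuts}, i.e., comparisons with real numbers.
Given the outcomes, the values are uniform on a convex polytope. The
\emph{range} of an element is the interval of its possible values. To
\emph{bisect} an element is to cut it at its conditional median.

Join two elements if they were compared and their ranges overlap. The connected
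components are the \emph{clusters}. Relations between different clusters are
implied by the ranges, so clusters are independent. An element is \emph{free} if
it forms a cluster by itself; it is then uniform on its range. To
\emph{separate} a cluster, we repeatedly bisect a non-free element whose range
is longest in its current cluster.

\begin{lemma}\label{lem:cluster}
Let $0<\beta<1$, and consider a cluster with ranges $I_1,\dots,I_r$.
\begin{enumerate}[(a)]
\item Its joint density is at most $r!/\prod_i|I_i|$.
\item Separation ends almost surely. The final ranges $J_i$ satisfy
$\E\sum_i|J_i|^{-\beta}\le K_r\sum_i|I_i|^{-\beta}$, where
$1=K_1\le K_2\le\cdots$ depend only on $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I_i=(a_i,b_i)$. If $x_i<x_j$ is known, then $a_i\le a_j$ and $b_i\le b_j$.
So the polytope contains all points with $x_i=a_i+t_i|I_i|$ whose $t_i\in(0,1)$
are ordered like a fixed linear extension. This gives (a).

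Let $\delta$ be the least distance between two of the values. Suppose a range of
length $\lambda$ is bisected. It overlaps a range that is not longer, so
$\delta\le2\lambda$. By (a), both parts have length at least $\lambda/(2r!)$.
By the monotonicity of the endpoints, any other range that changes contains the
surviving part. Hence the process ends, and
$|J_i|\ge\min\{|I_i|,\delta/(4r!)\}$. Finally,
$\E\delta^{-\beta}=O(\max_i|I_i|^{-\beta})$ by (a).
\end{proof}

``With high probability'' (w.h.p.) means with probability $1-O(n^{-c})$ for any
prescribed $c$. We take union bounds over polynomially many events without
comment. For polynomially many martingale differences $X_j$, the inequalities of
Azuma~\cite{Azuma} and Freedman~\cite{Freedman}, applied to dyadic ranges of the
right-hand sides, give w.h.p.
\begin{align}
  \Bigl|\sum X_j\Bigr|&=O(\log n)\Bigl(n^{-1}+\bigl(\textstyle\sum c_j^2\bigr)^{1/2}\Bigr),
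  \label{eq:azuma}\\
  \Bigl|\sum X_j\Bigr|&=O(\log n)\Bigl(B+\bigl(\textstyle\sum \E(X_j^2\mid\text{past})\bigr)^{1/2}\Bigr).
  \label{eq:freedman}
\end{align}
In \eqref{eq:azuma} we assume $|X_j|\le c_j\le n^{O(1)}$ with predictable $c_j$,
and in \eqref{eq:freedman} we assume $|X_j|\le B$. In particular, an adapted sum
with terms in $[0,B]$ agrees w.h.p.\ with the sum of its conditional
expectations, up to a factor $1.1$ and an additive $O(B\log^2n)$. We refer to
this as \emph{concentration}.

\part{Fair Routines}\label{part:routines}

In this part, cuts at arbitrary real numbers are available and $n$ plays no
role. We fix $0<\beta<1$. Section~\ref{sec:model} states the result.
Section~\ref{sec:cut} shows how a fair cut can be made at a random point, and
Section~\ref{sec:factory} how the elements borrowed for this are paid back.
Sections~\ref{sec:smooth} and~\ref{sec:phase} complete the construction.

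\section{The Model}\label{sec:model}

\begin{definition}
A \emph{routine} starts with a \emph{pack} of $g$ free elements with range
$(0,1)$. It draws a random parameter $\omega$ and is deterministic afterwards.
It performs comparisons and cuts that are fair given $\omega$. It may
\emph{borrow} fresh free elements with ranges of its choice inside $(0,1)$. The
number of operations is bounded, and the lengths of borrowed ranges are bounded
below. In the end it declares some free elements to be \emph{outputs} and some
others to be \emph{returned}. The remaining elements are \emph{waste}.
\end{definition}

After $T$ fair operations we are in an event of probability $2^{-T}$, so all
lengths occurring in a routine are bounded below. By an affine map, a routine
can be run on any interval.

We identify an interval with the pair of its endpoints, and $\Leb$ is Lebesgue
measure on these pairs. Let $\nu$ and $\iota$ be the expected counting measures
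of the output ranges and of the borrowed ranges, divided by $g$. The
\emph{weight} of $I$ is $|I|^{-\beta}$, and $\wt(\nu)=\int|I|^{-\beta}d\nu$. A
waste cluster of size $r$ is charged $K_r$ times the total weight of its ranges.
The expected charge, divided by $g$, is the \emph{waste cost} $w$.

The outputs, or the returned elements, are \emph{safe} if their final ranges
stay at a distance bounded below from the ends of their initial ranges. A
routine is \emph{closed} if $\iota$ has a Lipschitz density, the returned ranges
also have the measure $\iota$, and the returned elements are safe. Weights are
at least $1$, so the measure $\nu$ of a closed routine has mass at least $1-w$.

The \emph{phase} of $I$ is $\theta(I)=\lg|I|\bmod1$. To \emph{trim} a free
element to an interval $G$, we bisect it until its range lies inside $G$, when
it is \emph{accepted}, or outside $G$, when it is \emph{rejected}.

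\begin{theorem}\label{thm:routine}
Let $\eps>0$, and let $f$ be a probability density on $\mathbb R/\mathbb Z$ with
values in $[0.68,1.4]$. There is a closed routine with safe outputs that
attaches an interval $G$ to each output range $J$, such that the following hold.
\begin{enumerate}[(a)]
\item There is a function $p\le C$ such that, for all $u$ and all Borel sets
$\Theta$,
\[
  \E\sum_{\text{outputs}}\frac{[u\in J\cap G]\,[\theta(J)\in\Theta]}{|J|}
  =p(u)\int_\Theta f.
\]
\item The outputs with $\dist(u,\partial G)\le x$ contribute at most
$Cx\int_\Theta f$ to this expectation.
\item If each output is trimmed to its $G$, the accepted elements have expected
weight at most $C$. The waste cost, including the rejected elements, is at most
$\eps$.
\end{enumerate}
The pack size, $C$, and all other bounds on the routine are independent of $f$.
\end{theorem}

Let $I\circ J$ be the image of $J$ under the increasing affine map from $(0,1)$
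onto $I$, and let $*$ be the corresponding convolution of measures. Under this
operation weights multiply and phases add. Routines can be combined as follows.

\begin{lemma}\label{lem:rules}
Let $\eta>0$. Operations (a)--(c) preserve closedness.
\begin{enumerate}[(a)]
\item \emph{Thinning and mixing.} We can replace $\nu$ by any smaller measure,
adding the removed weight to $w$. We can form convex combinations of routines.
\item \emph{Composition.} We can apply a second routine to a part $\nu'\le\nu_1$
of the outputs of a first one. The output measure becomes
$\nu_1-\nu'+(1-\eta)\nu'*\nu_2$, and the waste cost is at most
$w_1+\wt(\nu')(w_2+\eta)$. The second routine may depend on the range, provided
that its bounds are uniform.
\item \emph{Recycling.} We can reduce the waste cost from $w$ to $\eta$ by
adding outputs of weight at most $w$.
\item If $\nu_1$ and $\nu_2$ have densities, then $\nu_1*\nu_2$ is an increasing
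limit of measures with continuous densities of compact support in
$\{(a,b):0<a<b<1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), include the necessary coins in $\omega$ and use a common multiple of
the pack sizes.

For (b), run $M$ copies of the first routine with the same $\omega$. Given
$\omega$, boundedly many output ranges are possible. Each of them is expected at
least $2^{-T}M$ times, where $T$ bounds the number of operations. Forming packs
leaves a bounded number of each kind. For large $M$ we thus pack a fraction of
at least $1-\eta$ in expectation, and thinning makes this exact. The new
borrowed measure is an average of affine images of the old one, with scales
bounded below, so its density is Lipschitz.

For (c), separate the waste for a large bounded number of steps and output the
free elements. Apply Lemma~\ref{lem:cluster}(b) and dominated convergence.

For (d), truncate both densities to bounded functions of compact support. The
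convolution of two such functions on the affine group is continuous.
\end{proof}

\section{Random Cuts}\label{sec:cut}

\begin{lemma}\label{lem:attempt}
Given a point $c$ and a size $\sigma$, there is a fair procedure, called an
\emph{attempt}, that borrows two elements and produces a \emph{helper} with
probability $1/8$. A helper is a free element whose range has center $c$ and
whose length has a density on $[\sigma/16,\sigma/4]$.

The borrowed ranges have densities $O(\sigma^{-2})$ and lengths in
$[\sigma/4,\sigma]$. Their centers lie at a distance between $\sigma/16$ and
$\sigma/4$ from $c$, on a side of our choice.
\end{lemma}

\begin{proof}
Choose $(a,b)$ uniformly in $[\sigma/8,\sigma/4]\times[\sigma/3,\sigma/2]$. Put
$v=\sqrt{a^2+b^2}-b\in(0,a/2)$ and $c'=c+(a+v)/2$. Borrow $x$ with range
$(c'-a,c'+a)$ and $y$ with range $(c'-b,c'+b)$, and compare them.

If $x<y$, the density of $x$ at $u$ is proportional to $c'+b-u$, and its median
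is $c'-v$. Bisect $x$. If it falls below, its range has center $c$ and length
$a-v$. The median of $y$ is then $(c+c'+b)/2>c'$. Bisect $y$; if it falls above,
$x$ is free.

The derivatives $\partial c'/\partial a$, $\partial c'/\partial b$ and
$\partial(a-v)/\partial a$ are bounded away from $0$, which gives the claims on
densities. Reflection in $c$ gives the other side.
\end{proof}

Let $z$ be an element, not necessarily free, with conditional mean $c$ and range
$Z$, where $|Z|<\sigma/64$. A \emph{random cut} of $z$ takes a helper $y$ with
center $c$, compares it with $z$, and bisects $z$. Then it bisects $y$ as long
as $y$ is not free and its median lies outside $Z$.

\begin{lemma}\label{lem:cut}
A random cut is fair, and the point at which $z$ is cut has a density. The
helper becomes free with probability at least $1/2$. In that case the only new
constraint on the cluster of $z$ is the cut. The expected weight of a freed
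helper is $O(\sigma^{-\beta})$. A helper that is not freed has its value within
distance $|Z|$ of $Z$.
\end{lemma}

\begin{proof}
Let $L$ be the length of the helper. Its range contains $Z$, so $z<y$ has
probability $\E(c+L/2-z)/L=1/2$. Assume this outcome; the other one is
symmetric. If $F$ was the distribution function of $z$, its new median $v$
satisfies
\[
  \frac L2\Bigl(\frac12-F(v)\Bigr)=\int_{u<v}(c-u)\,dF(u)>0 .
\]
Thus $L$ is a locally Lipschitz function of $v$. As $L$ has a density, so has
$v$.

The density of $y$ is constant and maximal above $Z$. Its median therefore lies
above $Z$ whenever its range extends more than $|Z|$ beyond $Z$, and this holds
initially. The first time that $y$ falls above its median, it is free and its
range has length at least $(y-\sup Z)/2$. The claims follow.
\end{proof}

\section{Paying Back}\label{sec:factory}

We need a routine that produces more than it borrows. Producing partial orders
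in bulk and recycling them is familiar from median finding~\cite{SPP}.

Fix a power of two $\zeta\le1/8$, and put $c_0=2^{-22}$ and
$\sigma_0=\zeta/100$. Let $\Omega$ be the set of intervals with center in
$[\zeta,1-\zeta]$ and length in $[c_0^3\sigma_0,c_0\sigma_0]$. An attempt is
\emph{admissible} if $c\in[\zeta,1-\zeta]$, if
$c_0^2\sigma_0/12\le\sigma\le c_0\sigma_0/2$, and if the borrowed ranges are
displaced towards $1/2$. All ranges borrowed by admissible attempts lie in a
compact subset $\Omega'$ of the interior of $\Omega$.

\begin{proposition}\label{prop:factory}
There are $a>0$ and a routine with safe outputs such that
$\iota\le a\Leb|_{\Omega'}$ and $\nu=4a\Leb|_\Omega$.
\end{proposition}

The gain comes from binomial trees, in which one random cut affects many
elements. A \emph{tree of order $0$} is a single element. A tree of order $j+1$
is obtained by comparing the roots (maxima) of two independent trees of order
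$j$ on the same interval, which is fair by symmetry. The children of the root of
a tree of order $j$ are roots of trees of orders $0,\dots,j-1$.

\begin{proof}
\emph{Step 1: Dismantling a tree.}
Take a tree of order $j\ge1$ on $(0,x)$. Bisect the root, at $v=x2^{-2^{-j}}$,
and give up if it falls below. Otherwise bisect each child in turn. The density
of the child of order $i$ is $u^{2^i-1}$ times a non-increasing function that is
constant on $(0,v)$. So its median $x_i$ satisfies
$v2^{-2^{-i}}\le x_i\le x2^{-2^{-i}}\le v$. With probability $1/2$ the child
yields an independent tree on $(0,x_i)$, which we dismantle recursively.

The expected number $L_j$ of trees of order $0$ so obtained satisfies $L_0=1$
and $L_j=\frac14\sum_{i<j}L_i$. Hence $L_j=\frac14(5/4)^{j-1}\to\infty$. Their
ranges are of the form $(0,x')$ with $x'\ge x/16$.

\emph{Step 2: Many smooth outputs per attempt.}
A \emph{round} on $(0,1)$ builds a tree of order $j+1$, with $j$ large, and
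bisects its root. If the root falls above, it makes one attempt with
$\sigma=c_0/6$, and then a random cut of the root. Suppose that the attempt
succeeds and the helper is freed. Put $q=2^j$. The root now has a range $(a',b')$
with $a'^q\ge2^{-1/2}$; one end is fixed and the other has a density.

The largest child lies below a point $x\le a'$ with probability
$2x^q/(a'^q+b'^q)$. Its median is therefore given by $x^q=(a'^q+b'^q)/4$. This
point has a density and lies in $[1/2,a']$. We bisect the child and, if it falls
below, dismantle its tree. A round thus gives at least $L_j/32$ outputs per
attempt. Their ranges are $(0,y)$, where $y\ge1/32$ has a density.

Compose a round, a bisection that keeps the right half, and another round, scaled
to its interval. The outputs are $(y_1/2,\,y_1/2+y_1y_2/2)$ and have a
two-dimensional density. Do this twice and apply Lemma~\ref{lem:rules}(d). We get
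an output measure $\nu_0$ with a continuous density of compact support and
lengths at least $c_0$. Choose the order for the last round first, and each
earlier order much larger than the later ones. Then the mass of $\nu_0$ exceeds
the number of attempts per pack element by any prescribed factor.

\emph{Step 3: Spreading.}
Compare two elements with range $(0,1)$ and bisect the larger one $k$ times. Let
$x$ be the midpoint of its range. As $k\to\infty$, the law of $x$ tends to
$2x\,dx$. Bisect the smaller element twice. Apart from a set of $x$ of vanishing
probability, it becomes free with range $(x/2,3x/4)$ with probability $1/4$.

Compose this with its mirror image, whose parameter we call $x'$. The resulting
range has length $\lambda=xx'/16$ and right end $3x/4-2\lambda$. So the output
measures converge weakly, as $k\to\infty$, to a measure whose density is bounded
below on the intervals with right end in $[\zeta,0.51]$ and length in
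$[\sigma_0,2\sigma_0]$. We thin them by a continuous cutoff that keeps these
lengths and removes those outside $(\sigma_0/2,3\sigma_0)$. Call the results
$\kappa_k$ and their limit $\kappa$.

\emph{Step 4: Conclusion.}
Compose Step 3, Step 2, and a uniformly random number $i\le i_0$ of bisections
that keep the left half. Let $T\in\Omega$ have center at most $1/2$, and let $J$
be in the support of $\nu_0$. For a suitable constant $i_0$ and some $i\le i_0$,
we have $T=I\circ J\circ(0,2^{-i})$ with $|I|\in[\sigma_0,2\sigma_0]$. Since
$I\supseteq T$, its right end lies in $[\zeta,0.51]$.

Hence, with $\kappa$ in place of $\kappa_k$, the output density at $T$ is at
least $c(\zeta)>0$ times the mass of $\nu_0$. The density of $\nu_0$ is
continuous, so the output densities converge uniformly. Half of this bound
therefore holds for large $k$.

The sizes $\sigma$ of all attempts are admissible. The center of an attempt lies
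in $I$ and to the right of all outputs descending from its tree. We may thus
abandon trees whose attempt is not admissible, without affecting the density at
$T$. Then $\iota$ is at most $C(\zeta)\Leb|_{\Omega'}$ times the number of
attempts per pack element. Mix this routine with its mirror image, choose the
factor in Step 2 large enough, and thin.
\end{proof}

\begin{corollary}\label{cor:close}
Suppose that a routine returns nothing and has $\iota\le b\Leb|_{\Omega'}$ with
$b<a$. Then there is a closed routine with output measure $(1-b/a)\nu$ and waste
cost at most $w+C(\zeta)b$.
\end{corollary}

\begin{proof}
With probability $b/a$, run the routine of Proposition~\ref{prop:factory}
instead. Take a Lipschitz function $\phi$ between the indicators of $\Omega'$
and $\Omega$. Borrow and waste further elements until the borrowed density is
exactly $2b\phi$. Of the density $4b$ produced on $\Omega$, return $2b\phi$ and
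waste the rest.
\end{proof}

\section{Smoothing with Little Waste}\label{sec:smooth}

\begin{proposition}\label{prop:smooth}
For every $\eps>0$ there is a closed routine with waste cost at most $\eps$ and
safe outputs, whose output measure has a continuous density of compact support.
\end{proposition}

\begin{proof}
Take an interval $J$ and a point $p\le\inf J$, and dilate $J$ about $p$ by a
random factor that has a density. Call a measure \emph{left-smooth} if it is
dominated by a mixture of such laws. We first obtain a left-smooth output with
waste cost $O(\eps)$.

Choose $\zeta$ with $\zeta^{1-\beta}\le\eps$ and put $\sigma=c_0\sigma_0/2$. We
will choose $j$ large, and then a small power of two $\lambda<\sigma/64$. Bisect
all elements down to length $\zeta$. Waste those in the two outer intervals, at
cost $2\zeta^{1-\beta}$, and bisect the others down to length $\lambda$.

On each resulting interval, which we shift to $(0,\lambda)$, build trees of order
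$j$. Make random cuts of the root, repeating unsuccessful attempts, until it
falls below a cut. If a helper is not freed, waste it together with the tree.
Otherwise separate the tree and output its elements.

The successive cut points $v_1<\dots<v_i$ have a joint density, and the root ends
in $(v_{i-1},v_i)$, where $v_0=0$. Given $v_{i-1}/v_i$, the tree is a fixed
configuration dilated by $v_i$, which has a conditional density. Separation
commutes with dilations, so the output is left-smooth.

A tree needs at most two random cuts and sixteen attempts in expectation. So the
borrowed density, and the cost of wasting the attempts and the freed helpers, are
at most $C(\zeta)2^{-j}$. We choose $j$ so that this is small enough for
Corollary~\ref{cor:close} to give a cost of at most $\eps$.

It remains to bound the cost of the wasted trees. Let $x$ be the value of the
root. Before each cut its range contains $(x,\lambda)$. By
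Lemma~\ref{lem:cluster}(a), all ranges in a wasted cluster have length at least
$c_j(\lambda-x)$. The helper is independent of $x$, and it can fail to be freed
only if its value lies in $(-\lambda,2\lambda)$. This has probability
$O(\lambda/\sigma)$. The $i$-th cut takes place with probability at most
$2^{1-i}$. Apply H\"older's inequality with an exponent between $1$ and
$1/\beta$, and sum over $i$. The cost is at most
$C(j,\zeta)\lambda\cdot\lambda^{-\beta}$, which is at most $\eps$ for small
$\lambda$.

The same bound on the ranges shows that all final weights are integrable. So we
can stop after a large bounded number of operations, at an additional cost of
$\eps$. Now apply Corollary~\ref{cor:close}.

Compose such a routine with the mirror image of another one. The final interval
is dilated about two points on opposite sides of it. The corresponding
infinitesimal motions are linearly independent, so the output has a density. Do
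this twice and apply Lemma~\ref{lem:rules}(d). Each of the four routines is
chosen with a waste cost that is small relative to the output weight of its
predecessors.
\end{proof}

\section{Prescribing the Phase}\label{sec:phase}

\begin{lemma}\label{lem:phase}
There is a constant $C_0$ such that, for every small $\eta>0$ and every $f$ as in
Theorem~\ref{thm:routine}, some closed routine with safe outputs has
$\wt(\nu)\le C_0$, has $w\le C_0\eta$, and has output phases with density
proportional to $f$. Its bounds depend on $\eta$ but not on $f$.
\end{lemma}

\begin{proof}
Let $\nu_0$ come from Proposition~\ref{prop:smooth} with $\eps=1/4$. Recycle the
waste, apply the same routine to the recycled outputs, and repeat. The recycled
weight drops by a factor of $4$ each time. So we reach waste cost $O(\eta)$ with
an output measure of weight at most $\frac43\wt(\nu_0)$ and of the form
$\xi*\nu_0$.

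Let $\mu$ be the output of the $k$-fold composition of this routine, and let
$\rho$ be its normalized phase density. Then $\rho$ is a mixture of translates of
the $k$-th convolution power of the normalized phase density of $\nu_0$. That
density is bounded, so its powers tend to $1$ uniformly, as their Fourier series
show. Fix $k$, independently of $\eta$, such that $|\rho-1|\le0.02$. Then $\mu$
has bounded weight, waste cost $O(\eta)$, and mass $m=1-O(\eta)$.

With convolutions on $\mathbb R/\mathbb Z$, put
\[
  \chi=\tfrac12+\sum_{i\ge0}(\rho-1)^{*i}*(\rho-f).
\]
The term $i=0$ lies in $[-0.42,0.34]$, and the remaining terms add up to less
than $0.01$ in absolute value. Thus $0<\chi<\rho$. The sum has integral zero,
and hence $\rho-\chi+\rho*\chi=f$.

Run the routine for $\mu$. Select each output of phase $\theta$ with probability
$\chi(\theta)/\rho(\theta)$, and run the routine again on the selected ones. Thin
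the others by the factor $(1-\eta)m$. The phases now have the density
$(1-\eta)m^2f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:routine}]
Start with Proposition~\ref{prop:smooth}. In the coordinates left end and length,
thin the density to a function that is constant on each of finitely many disjoint
rectangles, all of the same width $\alpha$ in the first coordinate. The total
waste cost can be kept below $\eps/2$.

Bisect all outputs $k$ times, where $\lambda=2^{-k}<\alpha/4$. The output measure
is now a mixture of laws of translates $a+P$, where $a$ is uniform in
$(0,\alpha)$ and $c\lambda\le|P|\le\lambda$. Apply Lemma~\ref{lem:phase} to these
ranges, with $f$ translated by $\theta(P)$. The outputs are $J=a+J'$, where
$J'\subseteq P$ is independent of $a$ and has phase density $f$. Put
\[
  G=(\sup P+\xi,\ \inf P+\alpha-\xi),
\]
with $\xi$ independent and uniform in $(0,\lambda)$.

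A point $u\in G$ lies in $a+J'$ with probability exactly $|J'|/\alpha$. This
proves (a), and the choice of $\xi$ gives (b).

Trimming leaves an element with value $x$ a range of length at least
$\min\{|J|,\dist(x,\partial G)/2\}$. Given $J'$ and $G$, the density of $x$ is at
most $1/\alpha$, and $x\notin G$ confines $x$ to a set of measure at most
$4\lambda$. So the accepted elements have bounded weight, and the rejected ones
have weight $O(\lambda^{1-\beta})$, uniformly in $\eta$. The waste of
Lemma~\ref{lem:phase} costs $O(\eta\lambda^{-\beta})$. Choose $\lambda$ small
first, and then $\eta$.
\end{proof}

\part{Preparing the Elements}\label{part:prepare}

We return to sorting $n$ elements. Section~\ref{sec:setup} replaces real numbers
by pivots and states what the preparation achieves. Section~\ref{sec:store}
builds the store, Section~\ref{sec:strategy} gives the strategy, and
Section~\ref{sec:supply} analyzes the levels.

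\section{Set-up}\label{sec:setup}

Fix an integer $D\ge2$ and $0<\gamma\le1/(20D)$. Put
\[
  \beta=1-\gamma,\qquad Q=n^\gamma,\qquad s=2^{-\lfloor(\lg n)/D\rfloor},
\]
and let $n$ be large. We write $X\lesssim Y$ or $X=\tO(Y)$ if
$|X|\le C(\log n)^CY$, where $C$ may depend on $D$ and $\gamma$. The exponent in
$Q^{O(1)}$ \emph{depends only on $D$}; note that one factor $Q$ absorbs $\tO(1)$.
If an instruction below cannot be carried out, we finish by binary insertion.
This will not happen w.h.p., and events of such small probability contribute
$O(1)$ to the expected loss.

\subsection*{Pivots}
We first sort $m=\lfloor n/4\rfloor$ \emph{pivots}. They form the initial
\emph{list}. To cut at $a\in(0,1)$ now means to compare with the pivot whose rank
is nearest to $a(m+1)$, where ranks $0$ and $m+1$ stand for $\mp\infty$. The
space between the pivots of ranks $j$ and $j+1$ is the \emph{slot}
$u=(j+\frac12)/(m+1)$. The \emph{position} of an element is the slot that contains
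its value.

We record ranges and compute medians as if the cuts were exact. For a recorded
interval $I$, let $\ell(I)=n|I|$, and let $\|I\|$ be the distance between the
values of the corresponding pivots. W.h.p., for all $I$,
\begin{equation}\label{eq:regular}
  n\|I\|=\ell(I)+\tO\bigl(\sqrt{\ell(I)}+1\bigr),\qquad
  \#\{\text{elements with position in }I\}\lesssim\ell(I)+1 .
\end{equation}
In this part we condition on the values of the pivots, as Lemma~\ref{lem:loss}
permits.

From now on the weight of a range is $\min\{1,\ell(I)^{-\beta}\}$. By
\eqref{eq:regular}, the positions $u_i$ of all elements satisfy, for every finite
set $X$,
\begin{equation}\label{eq:near}
  \sum_i\min\{1,(n\dist(u_i,X))^{-\beta}\}\lesssim Q|X| .
\end{equation}
An element whose range has $\ell(I)<Q^{10}$ becomes \emph{idle}, and no idle
element is touched again before the very end. This rule also stops separation and
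trimming.

\begin{lemma}\label{lem:simulate}
\begin{enumerate}[(a)]
\item Run a routine on $I$. Suppose that each pack element and each borrowed
element has a range contained in the prescribed one, missing $O(\tau|I|)$ at each
end, where $Q\ell(I)^{-1/2}\le\tau=o(1)$. Given $\omega$, each sequence of
outcomes has its ideal probability times $1+O(\tau)$, so the loss is $O(\tau^2)$.
Ideally free elements are free, and safe ones have exactly their ideal ranges.
\item A bisection in a cluster of bounded size has loss $\tO(1/\ell(I))$, where
$I$ is the shortest range in the cluster. Lemma~\ref{lem:cluster}(b) remains
valid, if the constants $K_r$, $r\ge2$, are chosen large enough.
\end{enumerate}
\end{lemma}

\begin{proof}
Couple each element with a uniform point of its prescribed range by taking equal
quantiles. By \eqref{eq:regular}, its position differs from this point by
$O(\tau|I|)$. So the two executions differ with probability $O(\tau)$, while each
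ideal sequence of outcomes has probability bounded below. The actual ranges are
contained in the ideal ones. The range of a free element is determined by its own
cuts and its initial range. This proves (a).

For (b), use the same coupling on the product of the ranges, together with
Lemma~\ref{lem:cluster}(a). The proof of Lemma~\ref{lem:cluster}(b) applies to
the positions, since only distances of order at least $Q^{10}/n$ matter.
\end{proof}

\subsection*{Stages}
There are stages $d=1,\dots,D-1$. Stage $d$ starts with some \emph{active cells},
which are dyadic intervals of length $s^{d-1}$; initially the only one is
$(0,1)$. It divides them into cells of length $s^d$ and \emph{marks} a few of
these. The rest of the active cells is the region $R$ in which this stage inserts
elements. The marked cells are active in the next stage. Note that
$ns^d\ge Q^{20}$.

To control fluctuations we divide the algorithm into \emph{steps}, each of which
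has one or several ranges. A step is one of the following:
\begin{itemize}
\item a run of a routine, or a padding (Section~\ref{sec:strategy}), with its
interval as range;
\item any other comparison of this part, with the ranges of the cluster;
\item a comparison in Part~\ref{part:insert} of an element whose range $I$ meets
a marked cell and has $\ell(I)\ge Q^{10}$.
\end{itemize}
Summing over the ranges of all steps so far, let
\[
  V(u)=\sum_I[u\in I]\,\ell(I)^{-2}.
\]
The sum $\sum_uV(u)$ over all slots has the order of $\sum_I1/\ell(I)$. In our
algorithm, each element belongs to $\tO(1)$ packs and takes part in $\tO(1)$
steps other than runs. Applying \eqref{eq:regular} to each dyadic class of
lengths, and then the Cauchy--Schwarz inequality, we get
\begin{equation}\label{eq:V}
  \sum_{I\ni u}\ell(I)^{-1}\lesssim1,\qquad
  V(u)\lesssim Q^{-10},\qquad
  \sum_{I\ni u}\ell(I)^{-3/2}\lesssim\sqrt{V(u)} .
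\end{equation}

Some elements are set aside in a \emph{store}. We maintain the following
invariant w.h.p.
\begin{itemize}
\item[(I)] Every element outside the list is idle, or is free with its range in
an active cell. The numbers of active cells and of idle elements, the total
weight outside the list and the store, and $\sum_uV(u)$ are all at most
$Q^{O(1)}$.
\end{itemize}

A \emph{level} of a range $I$ is a number $t\in[1/4,1)$ such that $t\ell(I)$ is a
power of two. There are two of them, and they survive bisection. The
\emph{supply} of a set of free elements at a slot $u$ is
$\sum_i[u\in I_i]/(n\|I_i\|)$. For an element with range $I_i$ and chosen level
$t_i$, put $\ell_i=\ell(I_i)$ and
\[
  \kappa_i(t)=\min\Bigl\{1,\frac{Q^{10}}{\ell_i(t-t_i)^2}\Bigr\}.
\]

\begin{proposition}\label{prop:prepare}
Assume \textup{(I)}. At an expected loss of $Q^{O(1)}$, we can w.h.p.\ preserve
\textup{(I)}, mark $Q^{O(1)}$ cells, and reach the following state.

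Every element outside the list whose range meets $R$ is free and has a level. It
is either a \emph{driver}, whose range contains a marked cell, or a
\emph{waiter}, which is idle or has its range in $R$. Let $S(u,t)$ be the supply
of the elements of level at most $t$. There is a function $e$, known to the
algorithm, such that for all slots $u\in R$, all $t,t'\in[1/4,1]$, and
$t_*\in\{1/4,1\}$:
\begin{enumerate}[\upshape(S1)]
\item $S(u,t)=t-1/4+\tO(e(u,t))$.
\item The waiters with $|t_i-t|\le\delta$ have supply $\tO(\delta/Q+e(u,t))$ at
$u$.
\item $\sum_{\text{waiters}}[u\in I_i]\kappa_i(t)/\ell_i\lesssim e(u,t)$.
\item If $L\ge1$ and $\delta\ge L^{-1/2}$, at most $Q^{O(1)}L\delta$ waiters have
$\ell_i\le L$ and $|t_i-t_*|\le\delta$.
\item $\sqrt{V(u)}\le e(u,t)\lesssim1/Q$ and $e(u,t')\lesssim e(u,t)+|t-t'|/Q$.
Moreover, $\sum_{u\in R}\bigl(\int e(u,t)^2dt+e(u,t_*)^2\bigr)\le Q^{O(1)}$.
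\end{enumerate}
\end{proposition}

\section{The Store}\label{sec:store}

The store is built once, before stage $1$. For each $j\ge0$ with
$N=n2^{-j}\ge Q^{11}$, call $(2^{-j-2},2^{-j-1})$ and its mirror image in $1/2$ a
\emph{zone}. For this zone we aim at the following measure on ranges with levels.
\begin{itemize}
\item The level is uniform in $[0.3,0.9]$. It determines the length, which lies
in $[c2^{-j},2c2^{-j})$ for a small constant $c$.
\item The range is translated uniformly over a neighborhood of the zone.
\item The expected supply in the zone is $1/Q$ per unit of level, when it is
computed with $|I|$ in place of $\|I\|$.
\end{itemize}

\begin{lemma}\label{lem:store}
At an expected loss of $Q^{O(1)}$ we can w.h.p.\ carry out, for each zone, runs
with tolerance $\tau\le Q^3N^{-1/2}$ whose ideal output measures add up to this
measure. Afterwards \textup{(I)} holds.
\end{lemma}

\begin{proof}
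By bisecting $O(n/Q)$ fresh elements towards $0$, we obtain any desired constant
multiple of $N/Q$ elements with range $(0,2^{-j})$. Rescale this interval to
$(0,1)$, and use Proposition~\ref{prop:factory} with $\zeta=1/8$.

We make batches of $M_0=\lceil Q^8\rceil$, $M_1=2M_0$, $M_2=4M_0,\dots$ runs. For
batch $r$, divide the plane of intervals into squares of side
$\tau_r=Q^2M_r^{-1/2}$. A request to borrow a range in a square $T$ is served by
an output of the previous batch in the square $T+(\tau_r,-\tau_r)$. Its range is
contained in the requested one, so Lemma~\ref{lem:simulate} applies.

Up to factors $1+o(1)$, the expected demand on a square is at most $agQ^4$, and
the expected number of outputs available is $2agQ^4$. By concentration all
requests are served. For batch $0$ we make the $O(Q^8)$ required elements
directly, by cutting at the two desired endpoints. This succeeds with constant
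probability and loses $O(Q^8)$ in total. Each batch loses
$O(M_r\tau_r^2)=O(Q^4)$.

Stop when $M_r$ is a large constant times $N/Q$. Thin the outputs of this batch
to the desired measure, and assign the levels at random accordingly. Separate all
waste. Each run adds expected weight $O(N^{-\beta})$, and \eqref{eq:near} with
$X=\{0,1\}$ covers the initial bisections. This gives (I).
\end{proof}

These outputs, trimmed to their zones, form the store. By \eqref{eq:near} the
trimming preserves (I). Each store element gets a uniformly random \emph{tag}
$(\lambda,\lambda')$, a pair of powers of two in $[1/n,1]$. The \emph{pieces} of
its original range are the intervals obtainable by repeated bisection. Its
\emph{own piece} is the one with length in $[\lambda',2\lambda')$ that contains
its value, if there is such a piece.

For a power of two $\lambda$, let $\tau_\lambda=Q^2(n\lambda)^{-1/2}$. A
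\emph{$\lambda$-type} is a square of the grid with mesh
$h_\lambda=\lambda\tau_\lambda$ in the plane of intervals. Its \emph{hull} is the
union of its members, and its \emph{core} is their intersection. We only use
types whose members have length $\Theta(\lambda)$. For each of them fix the
exponent $k$ with $2^k/\ell(\text{hull})\in[0.4,0.8)$.

The \emph{stock} of the type initially consists of the store elements with first
tag $\lambda$ whose own piece $I$ belongs to the type and whose level is
$2^k/\ell(I)$. To \emph{deposit} an element with range $I$ in the type, we give it
the level $2^k/\ell(I)$ and add it to the stock. Before we first \emph{withdraw}
from a stock, we have to locate it. For this we bisect each store element for as
long as it might belong to the stock but is not known to.

\section{The Preparation Strategy}\label{sec:strategy}

Let $X$ be the set of endpoints of the zones and of the active cells. A range is
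\emph{proper} if $|I|\le c_1\dist(I,X)$. The constant $c_1$ is so small that
proper ranges in a zone are much shorter than the original store ranges there. At
the start of a stage, the non-idle elements outside the list and the store are
called \emph{raw}.

Let $F$ be the distribution function on $[1/4,1)$ with density proportional to
$1-[0.3\le t\le0.9]/Q$. For a run on $I$, we use Theorem~\ref{thm:routine} with
$\eps=1/32$, taking for $f$ the density of $-\lg(t\ell(I))\bmod1$ under $F$. For
uniform $t$ this density would lie in $[\ln2,2\ln2]$, so $f$ is admissible. Each
output receives a level drawn from $F$ conditioned on its phase.

\begin{strategy}[``Prepare'']\leavevmode
\begin{enumerate}[1.]
\item Bisect each raw element until its range is proper.
\item For the powers of two $\lambda$ in decreasing order, take the raw elements
with length in $[\lambda,2\lambda)$. If $n\lambda<Q^{11}$, make them idle.
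Otherwise do the following.
\begin{enumerate}[(a)]
\item Form packs within each $\lambda$-type. If $0<j<g$ elements of a type are
left, deposit them, and with probability $j/g$ withdraw a whole pack of this
type. This is a \emph{padding}.
\item Run the routine on each pack, using the hull as its interval. Serve a
request for a range in the $\lambda$-type $T$ from the stock of
$T+(h_\lambda,-h_\lambda)$. Deposit the returned elements in their
$\lambda$-types.
\item Trim the outputs and separate the waste. Bisect the waste and the rejected
elements twice; they become raw.
\end{enumerate}
\item Each run of this stage, on an interval $I$, puts mass $1/\ell(I)$ on each
endpoint of $I$ and spreads another $1/\ell(I)$ uniformly over $I$. Mark the
cells that touch $X$ or the range of an idle element. Also mark those in which
the cumulative mass passes a multiple of $1/Q$.
\item The accepted elements whose ranges contain a marked cell are the drivers.
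Bisect the other accepted elements and the store elements as long as their ranges
have an endpoint of a marked cell in their interior. Those that then meet $R$ are
the waiters.
\end{enumerate}
\end{strategy}

The raw elements created in 2(c) have lengths below $\lambda$ and are again
proper. Hence all types used have their hulls inside a zone and an active cell.

\begin{lemma}\label{lem:stock}
W.h.p.\ no stock runs out, and each type sees $\tO(Q^4)$ deposits and
withdrawals. The bisections that locate the stock of a $\lambda$-type satisfy
$\sum1/\ell(I)\lesssim Q^3/(n\lambda)$.
\end{lemma}

\begin{proof}
A type corresponds to an interval of order $h_\lambda$ for the left end and of
order $\tau_\lambda$ for the level. Taking the tags into account, its initial
stock has expected size of order
$(n/Q)h_\lambda\tau_\lambda/\log^2n=Q^3/\log^2n$. More generally, consider the
store elements that have a piece in the type. The expected number of those whose
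position is within $x\ge\lambda$ of the hull is $O(Q^3x/\lambda)$. Concentration
applies to both counts. A range of length $x$ is bisected during the search only
if the position is within $x$ of the hull. Summing over dyadic $x$ gives the last
claim.

No earlier operation has split an own piece that belongs to the type. Indeed,
locating stocks never goes below the own piece, and trimming to the zone and
item~4 only split ranges that cross the boundary of a zone or of a marked cell.

Only $\tO(n\lambda)$ runs can touch a given $\lambda$-type. The routine is
closed, with a Lipschitz density. So by Lemma~\ref{lem:simulate}, one run makes
$O(\tau_\lambda^2)$ exchanges with the type in expectation, and the expected net
change is $O(\tau_\lambda^3)$. There are thus $\tO(Q^4)$ exchanges. By
\eqref{eq:freedman} the net change is at all times
$\tO(Q^2+Q^4\tau_\lambda)=\tO(Q^2)$. Paddings add $O(1)$.
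\end{proof}

\begin{lemma}\label{lem:weight}
``Prepare'' has expected loss $Q^{O(1)}$. W.h.p.\ it preserves \textup{(I)} and
marks $Q^{O(1)}$ cells.
\end{lemma}

\begin{proof}
A range produced in item~1 has length at least a constant times $\dist(u_i,X)$.
By (I) and \eqref{eq:near}, the raw weight after item~1 is $Q^{O(1)}$.

Let $w$ be the total weight of all raw elements handled in item~2. Count a pack
with $g$ times the weight of its hull. Padding is unbiased, so the packs formed
from a type have at most the weight of its raw elements in expectation. By
Theorem~\ref{thm:routine}(c) and Lemma~\ref{lem:simulate}, a run creates at most
$2\cdot4\cdot\eps=1/4$ times the weight of its pack as new raw weight, in
expectation. Using concentration twice gives $w\le Q^{O(1)}+w/2$. So $w$, the
weight of the packs, and the weight of the trimmed outputs are $Q^{O(1)}$.

Every idle element created here has weight at least $Q^{-11}/2$, so there are
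$Q^{O(1)}$ of them. Since $1/\ell\le\ell^{-\beta}$, the total mass in item~3 is
$Q^{O(1)}$, and so is the number of marked cells. Item~4 is covered by
\eqref{eq:near}, applied to the endpoints of the marked cells.

The sum of $1/\ell(I)$ over the steps is now $\tO(1)$ times these weights, plus
$\tO(Q^3)$ times the weight of the packs for locating stocks. By
Lemma~\ref{lem:simulate}, the loss is $\tO(Q^4)$ times this sum.
\end{proof}

\section{Distribution of the Levels}\label{sec:supply}

\begin{proof}[Proof of Proposition~\ref{prop:prepare}]
It remains to verify (S1)--(S5). Supplies are monotone in the level and in the
length, so union bounds over these parameters can be restricted to a grid of
polynomial size.

Let $\mathcal F_\lambda$ consist of the waiters and of all deposits and
withdrawals so far whose ranges have length in $[\lambda,2\lambda)$. Each such
range is comparable to a range of the step that produced or used it. Hence
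$|\mathcal F_\lambda|\le Q^{O(1)}n\lambda$. Put
$\delta_\lambda=Q^5(n\lambda)^{-1/2}$ and
\begin{align*}
  b_\lambda(u,t)&=\min\Bigl\{\frac{\delta_\lambda}{Q},\
  \sum_{i\in\mathcal F_\lambda}
  \frac{[u\in I_i]\,\kappa_i(t)+[\dist(u,\partial I_i)\le\lambda\delta_\lambda]}{\ell_i}\Bigr\},\\
  e(u,t)&=Q^3\sqrt{V(u)}+\sum_\lambda b_\lambda(u,t).
\end{align*}

We will use the following consequence of Theorem~\ref{thm:routine}(a),(b). Take a
run on $I\ni u$. Its accepted elements with length at most $x$ and level in a
given interval of length $\delta$ have expected supply
\begin{equation}\label{eq:short}
  O\bigl(\min\{1,x/|I|\}\,\delta/\ell(I)\bigr)
\end{equation}
at $u$. Indeed, if $x/|I|$ is small, such a range arises only by trimming, and it
lies within $2x$ of $\partial G$.

\emph{Proof of \textup{(S4)}.}
We prove the bound for all members of the $\mathcal F_\lambda$. Levels in the
store are at distance at least $0.05$ from $t_*$, so for them it follows from the
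bound on $|\mathcal F_\lambda|$. For accepted elements that were not bisected in
item~4, sum \eqref{eq:short} with $x=L/n$ over slots and runs. This gives
$O(L\delta\sum1/\ell(I))$, and concentration applies.

The other accepted elements in question have their positions within $2L/n$ of an
endpoint of a marked cell. By \eqref{eq:short}, \eqref{eq:V} and concentration,
every interval of length $4L/n$ contains the positions of $\tO(L\delta+1)$
accepted elements with the relevant levels. There are $Q^{O(1)}$ such endpoints.

\emph{Proof of \textup{(S5)}.}
The bounds on $e$ follow from \eqref{eq:V} and $\delta_\lambda=O(1)$. If
$|t-t'|\le\delta_\lambda$, then $b_\lambda$ changes by a bounded factor.
Otherwise $b_\lambda\le|t-t'|/Q$.

Sum the second entry of the minimum over $u$. Its integral over $t$ is
$O(|\mathcal F_\lambda|\delta_\lambda)$. Its value at $t_*$ is at most
$Q^{O(1)}n\lambda\delta_\lambda$, by the bound just proved with dyadic $\delta$.
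Multiplying by the first entry gives $Q^{O(1)}$ in both cases.

\emph{Proof of \textup{(S1)}.}
We estimate three sums.

First, consider the sum of the conditional densities of all non-pivots at the
midpoint of the slot $u$, divided by $n$. Here we also condition on the values of
the elements inserted so far, none of which lies in an active cell. This sum is a
martingale that starts at $(n-m)/n$ and ends at $S(u,1)$. By
Lemma~\ref{lem:cluster}(a), a step changes it by $\tO(1/\ell(I))$ for each of its
ranges $I\ni u$. For insertions in earlier stages the same holds by
Lemma~\ref{lem:invariant} below, since $u$ is at least $s^d$ away from $X$. Thus
\eqref{eq:azuma} gives
\begin{equation}\label{eq:total}
  S(u,1)=3/4+\tO\bigl(\sqrt{V(u)}\bigr).
\end{equation}

Second, we claim that the store elements of level at most $t$ have supply
\begin{equation}\label{eq:storesupply}
  \bigl|[0.3,0.9]\cap[0,t]\bigr|/Q+\tO(e(u,t)).
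\end{equation}
The ideal output of the runs in Lemma~\ref{lem:store} gives the main term. The
relative error of each such run is $O(Q^3\ell(I)^{-1/2})$, which adds up to
$\tO(Q^3\sqrt{V(u)})$ by \eqref{eq:V}. Later bisections preserve the supply in
expectation. All fluctuations are bounded by \eqref{eq:azuma}.

For a deposit or a withdrawal, replace its term $[u\in I_i][t_i\le t]/(n\|I_i\|)$
by the corresponding term of the core of its type. After this replacement a
padding has mean zero. A run touches $O(\tau_\lambda^{-2})$ types, each with
expected net change $O(\tau_\lambda^3)$, so it has mean
$O(\tau_\lambda/(n\lambda))$. Again the total is $\tO(Q^3\sqrt{V(u)})$.

The replacement itself has relative error $O(\tau_\lambda)$, which is harmless
for the same reason, unless $u$ is within $h_\lambda$ of an endpoint or $t$ is
within $O(\tau_\lambda)$ of the level. For given $u$, $t$ and $\lambda$, only
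$O(1/\tau_\lambda)$ types are exceptional in this way. By Lemma~\ref{lem:stock}
they contribute $\tO(Q^4/(\tau_\lambda n\lambda))=\tO(\tau_\lambda)$, which is
less than $\delta_\lambda/Q$. Each exceptional term also occurs in the sum
defining $b_{\lambda'}$ for some $\lambda'=\Theta(\lambda)$. This proves
\eqref{eq:storesupply}.

Third, sum $[u\in J_i\cap G_i]\,([t_i\le t]-F(t))/(n\|J_i\|)$ over the outputs of
this stage. By Theorem~\ref{thm:routine}(a), each run contributes zero in ideal
expectation. Trimming and item~4 preserve the sum in expectation. As before, the
sum ends up as $\tO(Q^3\sqrt{V(u)})$. So, up to this error, a fraction $F(t)$ of
the supply of the accepted elements has level at most $t$. Together with
\eqref{eq:total}, \eqref{eq:storesupply} and the definition of $F$, this is (S1).

\emph{Proof of \textup{(S2)}.}
For the store, use \eqref{eq:storesupply} and (S5). Now let $x$ be the length of
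the component of $R$ that contains $u$. An accepted range that contains $u$ but no
marked cell has length at most $3x$. By item~3, the component carries mass at most
$1/Q$. A run on $I\ni u$ either has an endpoint in the component or covers it. In
both cases it puts mass at least $\min\{1,x/|I|\}/\ell(I)$ there. So the sum of
\eqref{eq:short} over the runs, with $3x$ in place of $x$, is $O(\delta/Q)$.

Apply concentration to each dyadic class $\lambda$ of lengths. The additive error
$\tO(1/(n\lambda))$ is needed only if some range of this class contains $u$, and
then it is $\tO(\sqrt{V(u)})$. Item~4 adds $\tO(\sqrt{V(u)})$ by
\eqref{eq:azuma}.

\emph{Proof of \textup{(S3)}.}
Let $y_\lambda$ be the contribution of the waiters in $\mathcal F_\lambda$. By
(S2) with $\delta=2^j\delta_\lambda$ for $j\ge0$, we have
$y_\lambda\lesssim\delta_\lambda/Q+e(u,t)$. Hence
$y_\lambda\lesssim\min\{y_\lambda,\delta_\lambda/Q\}+e(u,t)\le2e(u,t)$.
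\end{proof}

\part{Inserting the Elements}\label{part:insert}

We start from the state given by Proposition~\ref{prop:prepare}.
Section~\ref{sec:insert} describes the insertion. Section~\ref{sec:counts} shows
that the list grows as planned, and Section~\ref{sec:uniform} that the positions
available to an element are almost equally likely. The losses are added up in
Section~\ref{sec:final}.

\section{The Insertion Strategy}\label{sec:insert}

\begin{proposition}\label{prop:insert}
At an expected loss of $Q^{O(1)}s^{-2}$, we can w.h.p.\ establish \textup{(I)}
with the marked cells as active cells.
\end{proposition}

We first replace $e$ by a majorant that dominates its own averages, a standard
device from the theory of $A_1$ weights~\cite{CR}. For all slots $u$, let
\[
  W(u,t)^2=\sum_{v\in R}\frac{e(v,t)^2}{1+n|u-v|}.
\]
The kernel has sum $\tO(1)$. So $W\ge e$ on $R$, and $W$ satisfies the upper
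bounds in (S5). The average of the kernel over an interval $I$ is $\tO(1)$ times
its value at any point $u$ of $I$; to see this, distinguish whether
$|u-v|\le2|I|$. Therefore
\begin{equation}\label{eq:A1}
  \text{the average of }W(\cdot,t)^2\text{ over }I\text{ is }\tO(W(u,t)^2)
  \text{ for each }u\in I .
\end{equation}
The same then holds without the squares.

A \emph{gap} is the space between two neighbors in the current list. For a range
bounded by arbitrary list elements, $|I|$ and ``$u\in I$'' refer to the slots that
meet it.

\begin{strategy}[``Insert'']
A time $t$ runs from $1/4$ to $1$. Operations are carried out when they are due.
An operation whose due time has already passed is carried out at once.

\emph{Drivers.} A driver with range $I$ and level $t$ is due at time $t$. Let
$t\ell(I)=2^k$. Divide $I$ into \emph{atoms} as follows. Each gap in $I\cap R$ is
an atom. Each intersection $P$ of $I$ with a marked cell is divided into
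$\lceil t\ell(P)\rceil$ equal atoms. In one marked cell contained in $I$, adjust
this number so that there are exactly $2^k$ atoms in all, provided that it changes
by at most a half. Now do binary search on the atoms. Stop when the range is a gap
in $R$, and insert the element there, or when the range lies in one marked cell.

\emph{Waiters.} A non-idle waiter $i$ is treated in rounds $j=0,1,\dots$\,. In
round $j$ it has a range $I_{ij}$, and we let $2^k=t_i\ell_i2^{-j}$. Put
\[
  T_{ij}=\frac{2^k}{\ell(I_{ij})},\qquad
  \Delta_{ij}=Q^{1/4}\bigl(\text{average of $W(\cdot,t_i)$ over $I_{ij}$}+2^{-k/2}\bigr).
\]
The round is due at time $\min\{1,T_{ij}-\Delta_{ij}\}$. Let $c$ be the number of
gaps in $I_{ij}$ at that moment. If $t=1$ or $c>2^k$, the round is
\emph{irregular}, and we insert the element by ordinary binary search. Otherwise
choose one end of the range at random, and ask whether the element lies in the
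$2^{k-1}$ gaps at this end. If it does, insert it with $k-1$ further comparisons.
If not, it goes on to the next round, unless it has become idle.
\end{strategy}

A binary search, once begun, is completed even if the range becomes short.

\section{Growth of the List}\label{sec:counts}

Let $u_i$ be the position of waiter $i$. Call a round \emph{lucky} if the chosen
end is the one nearer to the element in terms of gaps, with ties going to the
left. This is a fair coin, independent of all values, and a lucky round is the
last one. So the waiter reaches only rounds $j\le N_i$, where the $N_i$ are
independent and $\mathbb P(N_i\ge j)=2^{-j}$. For a large constant $C$, call the
waiter \emph{uncertain at time $t$} if
\[
  |t-t_i|\le Q^{1/2}W(u_i,t)+CQ^5(2^{N_i}/\ell_i)^{1/2}.
\]
A waiter that is or becomes idle is always uncertain.

\begin{lemma}\label{lem:counts}
W.h.p.\ the following hold for all times $t$ and all intervals $T\subseteq R$
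between list elements.
\begin{enumerate}[(a)]
\item $T$ contains the values of $\tO(\sum_{u\in T}W(u,t)+1)$ uncertain waiters.
\item Any other waiter is untouched if $t<t_i$, and inserted if $t>t_i$.
\item The number of gaps in $T$ is
$tn\|T\|+\tO\bigl(\sum_{u\in T}W(u,t)+\sqrt{n\|T\|}+1\bigr)$.
\item Round $j$ of waiter $i$ takes place within time $\tO(\Delta_{ij})$ of $t_i$,
and it has $|c-2^k|\lesssim2^k\Delta_{ij}$. It is irregular only at time $1/4$ or
$1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given the pivots and the outcome of the preparation, the drivers and waiters are
independent and uniform on their ranges. By (S2) with $\delta=2Q^{1/2}W(u,t)$ and
by (S3), a slot $u$ contains $\tO(W(u,t))$ uncertain waiters in expectation.
Concentration gives (a); by (S5), a fine grid of times suffices. Likewise, by
\eqref{eq:regular}, (S1) and \eqref{eq:freedman}, the number of pivots and of
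elements with level at most $t$ in $T$ satisfies the estimate in (c). Hence (b)
implies (c), with a fixed implied constant.

We prove (b) and (d) by induction over the operations. Fix a waiter and drop the
index $i$ from $I_{ij}$, $T_{ij}$ and $\Delta_{ij}$. By \eqref{eq:A1},
\begin{equation}\label{eq:Delta}
  \Delta_{j'}\lesssim\Delta_j\lesssim
  Q^{1/4}\bigl(W(u_i,t_i)+(2^j/\ell_i)^{1/2}\bigr)\lesssim Q^{-3/4}
  \qquad(j'\le j).
\end{equation}
Whenever (c) holds at time $t$, it shows together with (S5) that the number of gaps
in $I_j$ is
\begin{equation}\label{eq:count}
  2^k\bigl(t/T_j+\tO(Q^{-1/4}\Delta_j+|t-t_i|/Q)\bigr).
\end{equation}
For $|t-t_i|\lesssim\Delta_j$ the error term is $o(\Delta_j)$.

Write $d_j=1-c/2^k$ for the deficit in round $j$. If the round takes place at time
$T_j-\Delta_j$, then \eqref{eq:count} gives $0<d_j\le5\Delta_j$. If a round $j\ge1$
follows its predecessor at once, then $d_j=2d_{j-1}\ge0$, and $t\ge T_j-\Delta_j$
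again gives $d_j\le5\Delta_j$.

It remains to check the times. Round $0$ takes place within $\Delta_0$ of
$T_0=t_i$. Directly after round $j-1$, the range $I_j$ has $2^k(1-2d_{j-1})$ gaps.
By \eqref{eq:count} and \eqref{eq:Delta}, both $T_j$ and the next due time are then
within $\tO(\Delta_j)$ of the current time. There are at most $\lg n$ rounds, so
they are within $\tO(\Delta_j)$ of $t_i$. With \eqref{eq:count} for the rounds at
times $1/4$ and $1$, this gives (d).

By \eqref{eq:Delta} and (S5), the waiter is uncertain at all times within
$\tO(\Delta_j)$ of $t_i$. Our bound on a pending due time used (c) only at earlier
moments. So (b) persists, and the induction continues.
\end{proof}

\begin{lemma}\label{lem:invariant}
W.h.p.\ \textup{(I)} holds after ``Insert'', with the marked cells as active cells.
Let $u$ be a slot in a marked cell at distance at least $Q^{10}/n$ from its ends.
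Then only steps change the conditional density of an element at $u$, and a step
with range $I$ changes it by $\tO(1/|I|)$.
\end{lemma}

\begin{proof}
A driver is inserted or ends in a marked cell. If its range meets a marked cell and
is split further, then it contains an endpoint of a marked cell. By
\eqref{eq:regular}, the number of atoms in an interval is comparable to its $\ell$,
up to factors and additive terms $\tO(1)$. So the two parts have comparable lengths,
which gives the second claim. Moreover, \eqref{eq:near} for the endpoints of the
marked cells bounds the new weight, the number of new idle drivers, and the increase
of $\sum_uV(u)$ by $Q^{O(1)}$.

A waiter is inserted or becomes idle. Since $\sum_i1/\ell_i\lesssim\sum_uV(u)$,
concentration gives
\begin{equation}\label{eq:current}
  \sum_{\text{waiters}}\min\{1,2^{N_i}/\ell_i\}\le Q^{O(1)}.
\end{equation}
Each idle waiter contributes at least a constant times $Q^{-10}$ to this sum.
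\end{proof}

\section{Almost Uniform Positions}\label{sec:uniform}

An element about which nothing is known falls into all gaps with equal probability.
This is the P\'olya urn on which the optimality proof in~\cite{ADHKP} rests. In our
situation, the ranges of the uninserted elements carry information on the lengths
of the gaps. We show that this information is small.

Suppose that at time $t$ a driver or a round of a waiter begins, with range $I$. We
condition on the history, on the values of all list elements outside the interior of
$I\cap R$, and on the values of all non-free elements. For a gap $j$ in $I\cap R$,
let $w_j$ be its length in terms of values. Let $\bar w_j$ be the average length of
the gaps in its component of $I\cap R$; this number is fixed by the conditioning, and
$\bar w_j\lesssim1/n$. Put $z_j=\E w_j/\bar w_j$. The element lies in gap $j$ with
probability $z_j\bar w_j/\|I\|$.

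\begin{lemma}\label{lem:uniform}
W.h.p.\ we always have
\[
  \sum_j(\sqrt{z_j}-1)^2\lesssim\sum_{u\in I\cap R}W(u,t)^2+Q^{O(1)}.
\]
\end{lemma}

\begin{proof}
Let $i$ run over the uninserted elements whose current ranges $I'_i$ meet $I\cap R$,
and put $\ell'_i=\ell(I'_i)$. By (I) and \eqref{eq:current} we have
$\sum_i1/\ell'_i\le Q^{O(1)}$. Let $v_i(w)$ be the length of $I'_i$ as a function of
the gap lengths, and let $\bar v_i=v_i(\bar w)$.

Let $\pi_0$ be the law under which the gap lengths of each component are uniform on
their simplex, independently. The conditional law $\pi$ of $w$ has density
proportional to $\prod_iv_i(w)$ with respect to $\pi_0$. By $\ln x\le x-1$ and
Jensen's inequality, the relative entropy satisfies
\[
  \mathrm{KL}(\pi\,\|\,\pi_0)\le
  \sum_i\Bigl(\E_\pi\frac{v_i}{\bar v_i}-1\Bigr)-\sum_i\E_{\pi_0}\ln\frac{v_i}{\bar v_i}.
\]

Under $\pi_0$, the total length of $c$ gaps in one component is a scaled beta
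variable. The expected logarithm of its ratio to its mean is at least $-1/c$, because
the digamma function lies between $\ln x-1/x$ and $\ln x$. A range covers at most two
components partially. By concavity,
$-\E_{\pi_0}\ln(v_i/\bar v_i)\le2\max_j\bar w_j/\bar v_i$.

The numbers $z_j-1$ add up to zero in each component. So the first sum equals
$\sum_j(z_j-1)y_j$, where
\[
  y_j=\bar w_j\Bigl(\sum_{i:\,j\subseteq I'_i}\frac1{\bar v_i}-(1-t)n\Bigr).
\]

For a lower bound, normalize each component with $c$ gaps to total length $1$ and
multiply it by an independent gamma variable of shape $c$. This preserves the relative
entropy. It turns $\pi_0$ into independent standard exponentials, and $\pi$ into a law
with means $z_j$. Hence
$\mathrm{KL}(\pi\,\|\,\pi_0)\ge\sum_j(z_j-1-\ln z_j)\ge\sum_ja_j^2$, where
$a_j=\sqrt{z_j}-1$. Since $z_j-1=a_j^2+2a_j$, we conclude that
\begin{equation}\label{eq:entropy}
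  \sum_ja_j^2\lesssim\sum_jy_j^2+\sum_i\frac{1}{n\bar v_i},
  \qquad\text{provided that all }|y_j|\le\tfrac14 .
\end{equation}

It remains to bound $y_j$. Let gap $j$ lie in the slot $u$, and put
$V'_j=\sum_{i:\,j\subseteq I'_i}(\ell'_i)^{-2}$. The bounds \eqref{eq:V} hold for these
sums as well, for the same reason, and $\sum_jV'_j\le Q^{O(1)}$. Apply
Lemma~\ref{lem:counts}(c) to each partially covered component and to its intersection
with $I'_i$. With \eqref{eq:A1} we get, for $j\subseteq I'_i$,
\[
  \bar v_i=\|I'_i\|\bigl(1+\tO(W(u,t)+(\ell'_i)^{-1/2})\bigr).
\]

By Lemma~\ref{lem:counts}(b) and (S1), the sum $\sum_{i:\,j\subseteq I'_i}1/(n\|I'_i\|)$
is $1-t+\tO(W(u,t))$, apart from the initial and current terms of the uncertain
waiters. Those that were idle from the start contribute $\tO(W(u,t))$ by (S3). For the
others, consider the ranges of length about $\lambda$ that contain the gap.
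Lemma~\ref{lem:counts}(a) and \eqref{eq:A1} show that there are
$\tO(n\lambda W(u,t)+1)$ of them. If there is one at all, then
$1/(n\lambda)\lesssim\sqrt{V(u)}+\sqrt{V'_j}$.

Altogether $|y_j|\lesssim W(u,t)+\sqrt{V'_j}\lesssim1/Q$. Each slot contains $\tO(1)$
gaps, so \eqref{eq:entropy} gives the result.
\end{proof}

\section{Proof of the Main Result}\label{sec:final}

\begin{proof}[Proof of Proposition~\ref{prop:insert}]
By Lemma~\ref{lem:invariant}, only the loss remains to be bounded. For each driver or
waiter let
\[
  A_i=\frac1{\ell_i}\sum_{u\in I_i\cap R}W(u,t_i)^2 .
\]
Fix $u\in R$, and cover $[1/4,1]$ from left to right by intervals $[t,t+W(u,t)]$. By
(S5), $W(u,\cdot)$ varies by a factor $\tO(1)$ on each of them. By (S1), the levels in
such an interval have supply $\tO(W(u,t))$. Hence
\begin{equation}\label{eq:A}
  \sum_iA_i\lesssim\sum_u\Bigl(\int W(u,t)^2dt+W(u,1)^2\Bigr)\le Q^{O(1)} .
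\end{equation}
We also have $\sum_i1/\ell_i\le Q^{O(1)}$.

\emph{Drivers.}
Let $\Gamma$ be the required adjustment of the number of atoms. The range consists of
$Q^{O(1)}$ parts in $R$ and in marked cells. So Lemma~\ref{lem:counts}(c) and the
Cauchy--Schwarz inequality give $\Gamma^2\lesssim\ell_i^2B_i$, where
$B_i=A_i+Q^{O(1)}/\ell_i$. Recall that $s\ell_i\le ns^d$.

If the adjustment is not made, then $|\Gamma|\ge ns^d/8$ and hence $s^2\lesssim B_i$.
The loss, which is $O(\log n)$, is then $\tO(B_i/s^2)$.

Otherwise apply Lemma~\ref{lem:tree} with $M=tn\|I_i\|$. A gap has $q_L=1$ and
$m_L=z_j\,tn\bar w_j$. On a component $P$ with $c$ gaps, the sum of
$(\sqrt{tn\bar w_j}-1)^2$ is $(\sqrt{tn\|P\|}-\sqrt c)^2$. By
Lemma~\ref{lem:counts}(c), this is $\tO(\sum_{u\in P}W(u,t)^2+1)$. With
Lemma~\ref{lem:uniform}, the gaps contribute $\tO(\ell_iB_i)$ to the sum in
Lemma~\ref{lem:tree}.

Each marked cell contains $O(\log n)$ leaves, and $q_L$ is the number of atoms of such a
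leaf. By \eqref{eq:regular} we have $m_L=q_L+\tO(\sqrt{q_L})$, with an additional error
of $O(q_L|\Gamma|/(ns^d))$ in the adjusted cell. These leaves contribute
$Q^{O(1)}+\tO(\Gamma^2/(ns^d))\lesssim\ell_iB_i/s$. So the loss is $\tO(B_i/s)$.

By \eqref{eq:A}, all drivers together lose at most $Q^{O(1)}s^{-2}$.

\emph{Regular rounds.}
Apply Lemma~\ref{lem:tree} with $M=c$. There are $2^{k-1}$ leaves that are single gaps,
with $q_L=1$. One more leaf has $q_L=2^{k-1}$ and consists of $c-2^{k-1}$ gaps. By
Lemmas~\ref{lem:uniform} and~\ref{lem:counts}(d), and by \eqref{eq:A1} and
\eqref{eq:Delta}, the loss is at most
\[
  Q^{O(1)}\bigl(W(u_i,t_i)^2+2^j/\ell_i\bigr).
\]
We have $\E W(u_i,t_i)^2\lesssim A_i$, and round $j$ is reached with probability at most
$2^{-j}$. The expected total is $Q^{O(1)}$.

\emph{Irregular rounds.}
Here $q_L\ne1$ for $O(|c-2^k|)$ leaves, which adds $\tO(\Delta_{ij})$ to the previous
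bound. By Lemma~\ref{lem:counts}(d), \eqref{eq:Delta} and (S5), such a round requires
\[
  |t_i-t_*|\lesssim\Delta_{ij}\lesssim
  Q^{1/4}\max\bigl\{W(u_i,t_*),(2^j/\ell_i)^{1/2}\bigr\}
\]
for some $t_*\in\{1/4,1\}$. By (S2), the rounds in which the first entry is the larger
one contribute $\tO(Q^{1/4}\sum_uW(u,t_*)^2)\le Q^{O(1)}$ in expectation. For the other
rounds, take the waiters with $\ell_i\in(L/2,L]$ and apply (S4) with
$\delta=\tO(Q^{1/4})(2^j/L)^{1/2}$. They contribute at most
$2^{-j}Q^{O(1)}L\delta^2\le Q^{O(1)}$ for each $j$ and each dyadic $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Sort the pivots optimally and build the store. Then run ``Prepare'' and ``Insert'' for
$d=1,\dots,D-1$. By Lemma~\ref{lem:store} and Propositions~\ref{prop:prepare}
and~\ref{prop:insert}, the expected loss is $Q^{O(1)}s^{-2}$.

By (I) and \eqref{eq:regular}, at most $Q^{O(1)}ns^{D-1}\le Q^{O(1)}n^{1/D}$ elements
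remain, including the idle ones. We insert them by binary search, losing $O(\log n)$
each.

The total expected loss is thus at most $Q^{c(D)}n^{2/D}$, with $c(D)$ independent of
$\gamma$. Choose $\gamma\le1/(Dc(D))$. Lemma~\ref{lem:loss} gives
\[
  \bar S(n)-\lg n!\le\bar S(\lfloor n/4\rfloor)-\lg(\lfloor n/4\rfloor!)+O(n^{3/D}).
\]
Hence $\bar S(n)-\lg n!=O(n^{3/D})$, and $D$ is arbitrary.
\end{proof}

\section{Future Work}

The constants in Part~\ref{part:routines} come from limiting arguments, so we have no
explicit rate for the exponent $o(1)$. It would be interesting to know whether
$\bar S(n)-\lg n!$ is polylogarithmic. We do not even know whether it is unbounded.

Our insertion relies on the random order to make the list grow evenly. Whether an excess
of $n^{o(1)}$ is possible for deterministic algorithms in the worst case remains open. So
does the question whether it can be combined with a running time of $O(n\log n)$.

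\end{document}
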